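\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\TT}{\mathbb T^2}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\sP}{\mathsf s}
\newcommand{\eps}{\varepsilon}
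\newcommand{\dv}{\operatorname{div}}

\title[Nonzero Lyapunov exponents in the $C^\infty$ topology]
{Nonzero Lyapunov exponents in the $C^\infty$ topology\\
for conservative endomorphisms of the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, among all smooth area-preserving non-invertible local diffeomorphisms of the
two-torus, a $C^\infty$ open and dense set has nonzero Lyapunov exponents at almost every point.
No domination, bunching or homotopy condition is assumed.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1} \tableofcontents

\section{Introduction}\label{s.intro}

According to the theorem of Ma\~n\'e and Bochi~\cite{Boc02}, a $C^1$-generic area-preserving
surface diffeomorphism either is Anosov or has zero Lyapunov exponents almost everywhere.
Viana and Yang~\cite{VY} discovered that the analogous statement for linear cocycles breaks down
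when the base map is not invertible. Andersson, Carrasco and Saghin~\cite{ACS} carried this over
to derivative cocycles: they built $C^1$-open sets of area-preserving endomorphisms of $\TT$
with nonzero exponents and no dominated splitting. Further open sets were found in
\cite{Jan,RV,And}. All these examples are deformations of linear maps, designed to produce
hyperbolicity. They leave open how frequent nonzero exponents are.

Here we answer that question for smooth maps: nonzero exponents hold on a $C^\infty$ open and
dense set (Theorem~\ref{t.A}). The main step (Theorem~\ref{t.B}) is to remove a zero exponent
by a $C^\infty$-small perturbation, without any continuous invariant splitting.

The removal of zero exponents goes back to Shub and Wilkinson~\cite{SW}. Their approach, developed
by Ruelle~\cite{Rue} and by Saghin, Valenzuela-Henr\'\i quez and V\'asquez~\cite{SVV},
differentiates the exponent at a map whose invariant bundles are sufficiently regular.
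Baraviera and Bonatti~\cite{BB} treat all dominated splittings, but their perturbations are only
$C^1$-small. Liang, Marin and Yang~\cite{LMY} obtain $C^r$-density for certain partially
hyperbolic symplectic maps, through the Invariance Principle. For area-preserving surface
diffeomorphisms, nonzero exponents are known on sets of positive area for a dense set of maps
with a non-hyperbolic periodic point (Berger, Turaev~\cite{BT}) and for the standard map at large
parameters \cite{OAI,Sli}. We are not aware of an earlier result that gives nonzero exponents
almost everywhere, $C^\infty$-densely, in a whole space of conservative maps of dimension
greater than one.

The obstacle is recurrence. A $C^r$-small perturbation supported at scale $\rho$ has an intended
effect of order $\rho^r$ or less. Orbits return to its support with a probability that is only a
fixed power of $\rho$, and after returning they amplify the displacement they received.
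We control those orbits by adding many random parameters and integrating by parts with respect
to them. The cost is that of an interpolation problem with one node for each return.
The decisive observation is that this problem can be solved with half of the expected degree,
and then the cost is smaller than the reciprocal of the probability of the returns.

\section{Statement of results}\label{s.statement}

Let $m$ be the Lebesgue measure on $\TT=\mathbb R^2/\mathbb Z^2$, and let $\cE$ be the space of
non-invertible $C^\infty$ local diffeomorphisms $f:\TT\to\TT$ that preserve $m$, with the
$C^\infty$ topology. Writing $J=|\det Df|$, invariance means that
$\sum_{f(y)=x}1/J(y)=1$ for every $x$. In particular,
$$
\iota=\iota(f)=\min\log J>0 .
$$
Let $\lambda_+(f)\ge\lambda_-(f)$ be the integrals of the two Lyapunov exponents. Their sum is
$\int\log J\,dm$, and so $\lambda_+(f)>0$.

The transfer operator is $\cL\psi(x)=\sum_{f(y)=x}\psi(y)/J(y)$. We call $f$
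\emph{exponentially mixing} if, for some Sobolev exponent $s\in(0,1/2)$ and some $C,c>0$,
\begin{equation}\label{eq.mixing}
\Big\|\cL^n\psi-\int\psi\,dm\Big\|_{L^2}\le Ce^{-cn}\|\psi\|_{H^s}
\quad\text{for all $\psi\in H^s$ and $n\ge0$.}
\end{equation}
Then $m$ is ergodic, and the exponents equal $\lambda_\pm(f)$ almost everywhere.

\begin{main}\label{t.A}
There is an open and dense subset of $\cE$ whose elements are exponentially mixing and have two
nonzero Lyapunov exponents at $m$-almost every point.
\end{main}

The \emph{backward chain} $z_0,z_1,\dots$ is the Markov chain that goes from $z_k$ to each
$y\in f^{-1}(z_k)$ with probability $1/J(y)$. We write $\PP_x$, $\EE_x$ when $z_0=x$, and
$\PP$, $\EE$ for the two-sided stationary chain with marginal $m$, so that $z_{-k}=f^k(z_0)$.
For a covector $\xi$ at $z_0$, put
$$
\xi_n=Df^n(z_n)^*\xi\quad\text{and}\quad J_n=|\det Df^n(z_n)|.
$$
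Let $\cG\subset\cE$ be the $C^1$-open set of maps for which there is $N\ge1$ with
\begin{equation}\label{eq.gap}
\EE_x\log\big(\|\xi_N\|^2/J_N\big)>0\quad\text{for every $x$ and every unit covector $\xi$.}
\end{equation}

\begin{main}\label{t.B}
The functions $\lambda_\pm$ are $C^1$-continuous on $\cG$, and $\lambda_-$ does not vanish
identically on any non-empty $C^\infty$-open subset of $\cG$.
\end{main}

The continuity statement is a slight extension of \cite[Theorem~B]{ACS}, and it reflects the
mechanism of \cite{VY}. The new part is the second one.

\begin{example}
Every integer matrix with determinant of modulus at least $2$ defines an element of $\cE$.
So Theorem~\ref{t.A} gives robustly mixing maps with nonzero exponents in every non-invertible
homotopy class, arbitrarily close to the linear map. The set $\cG$ contains the examples without
dominated splitting in \cite{ACS}. Note that the term non-uniformly hyperbolic is reserved there
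for the case $\lambda_-<0$, whereas we allow either sign.
\end{example}

\begin{remark}
We make no claim in higher dimensions. The proof needs a backward orbit along which the Jacobian
grows faster than the norm of the derivative. On a surface, a zero exponent allows us to create
one.
\end{remark}

Sections~\ref{s.backward} to~\ref{s.gap} reduce Theorem~\ref{t.A} to Theorem~\ref{t.B}.
We then assume that $\lambda_-$ vanishes on an open set. In Section~\ref{s.source} we create an
expanding backward path, and we state a rigidity property: the weak Oseledets direction is
affine along the strong unstable curves of that path. Section~\ref{s.parts} contains the
integration by parts, and Section~\ref{s.rigidity} uses it to prove the rigidity property.
In Section~\ref{s.end} a local perturbation destroys that property, and both theorems follow.

\section{Backward orbits}\label{s.backward}

Throughout, $C$ and $c$ are positive constants that may change from line to line, and $L\ge2$
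bounds $\|Df\|$ and $\|Df^{-1}\|$ for all maps under consideration. An open subset of $\cE$
contains a $C^r$-ball of $\cE$ around each of its points, for some $r\ge2$. The letter $r$ always
denotes such an exponent. Cutting off a quadratic Hamiltonian gives the following fact.
\begin{itemize}
\item[(P)] An area-preserving affine map that is $O(R^{r+1})$-close to the identity in
$C^1(B(y,R))$ coincides on $B(y,R)$ with an area-preserving diffeomorphism that is supported in
$B(y,2R)$ and is $O(R)$-close to the identity in $C^r$.
\end{itemize}

\begin{lemma}\label{l.return}
Locally uniformly in $f$, for all $x,y\in\TT$, $n\ge0$, $k\ge1$ and $\rho>0$, both
$$
\PP_x\big(z_n\in B(y,\rho)\big)\quad\text{and}\quad\PP_x\big(d(f^k(z_n),z_n)\le\rho\big)
$$
are at most $C(\rho^c+e^{-cn})$. In particular, $m\{x:d(f^k(x),x)\le\rho\}\le C\rho^c$.
\end{lemma}

\begin{proof}
Let $\rho$ be small and $k_0=\lfloor c_0\log(1/\rho)\rfloor$, with $c_0$ small. Then $f^j$ is
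injective on $B(y,\rho)$ for $j=\min\{k_0,n\}$. Given $z_{n-j}$, at most one path ends in that
ball, and its probability is at most $e^{-\iota j}$. This proves the first bound.
If $k\ge k_0$, then $f^k(z_n)$ is determined by $z_{\max\{n-k,0\}}$, and the first bound applies
to the remaining steps. If $k<k_0$, take a multiple $k'\in[k_0,2k_0]$ of $k$, and note that
$d(f^k(z),z)\le\rho$ implies $d(f^{k'}(z),z)\le k'L^{k'}\rho\le\rho^{1/2}$.
For the last claim, integrate in $x$ and let $n\to\infty$.
\end{proof}

The next proof follows the pattern of the transversality arguments of Tsujii~\cite{Tsu05}.

\begin{proposition}\label{p.transversal}
For an open and dense set of maps $f\in\cE$ there is $N\ge1$ such that, for every $x$ and every
unit covector $\xi$,
\begin{equation}\label{eq.transversal}
\EE_x\log\|\xi_N\|>\EE_x\log\|Df^N(z_N)\|-N\iota(f)/4 .
\end{equation}
\end{proposition}

\begin{proof}
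Openness is clear. Fix $f$, a small $\eps>0$ and a large integer $K$. For large $n$, let
$\ell=\lceil\sqrt n\rceil$, $R=1/\lceil e^{\sqrt n}\rceil$ and $\sigma=R^{r+1}$.
Take three grids of squares of side $R$, shifted from one another by multiples of $(R/3,R/3)$.
Every point is at distance at least $R/6$ from the lines of one of them.

For each square choose, independently, an angle $\vartheta$ uniformly in $[0,\sigma]$ and a vector
$b$ uniformly in the disk of radius $\sigma R$. As in (P), take an area-preserving diffeomorphism
supported in the square which, at distance at least $R/10$ from the boundary, is the rotation by
$\vartheta$ about the center followed by the translation by $b$. Let $\varphi$ be the composition
of the three resulting layers, and $g=f\circ\varphi^{-1}$. Then $g\to f$ in $C^r$ as $n\to\infty$.
A step of the chain of $g$ is a step of the chain of $f$ followed by $\varphi$.

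Fix $(x,\xi)$. Call a path \emph{bad} if $\|\xi_n\|\le e^{-\eps n}\|Dg^n(z_n)\|$, and let
$\beta(g)$ be the probability of this. Run $K$ independent chains from $x$ for $n$ steps.
Call them \emph{separated} if the $\ell$-th point of each is at distance more than $10R$ from all
the other points of the $K$ paths. By Lemma~\ref{l.return}, this has probability $1-o(1)$,
uniformly in $g$. So, if $\beta(g)\ge\eps$, the chains are separated and all bad with probability
at least $\eps^K/2$.

We estimate the same probability averaged over $g$. At step $\ell$, assign to each chain a
square that contains its point at distance at least $R/6$ from the boundary. For separated chains,
the variables of these $K$ squares are used at that step only. Change variables from $b$ to the
image of the point. It follows that the probability is at most $4^K$ times that of the same event
in a modified experiment, in which these $K$ images are uniform in disks of radius $2\sigma R$
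and the $K$ angles are new independent variables. In that experiment the angles do not affect
the paths. Given everything else, a path is bad only if its angle brings a given covector within
$e^{-\eps n}L^{C\ell}$ of the most contracted direction of a given matrix. This has probability
$e^{-\eps n+O(\sqrt n)}$, independently for the $K$ chains. Hence
$\beta(g)\ge\eps$ has probability at most $e^{-\eps Kn/2}$ for large $n$.

Both sides of \eqref{eq.transversal}, for $g$ and $N=n$, are $e^{Cn}$-Lipschitz in $(x,\xi)$.
If $K$ is large, some $g$ has $\beta(g)<\eps$ at all points of an $e^{-Cn}$-net. For that $g$,
everywhere, $\EE_x\log\|\xi_n\|\ge\EE_x\log\|Dg^n(z_n)\|-C\eps n$.
\end{proof}

\section{Exponential mixing}\label{s.mixing}

\begin{proposition}\label{p.mixing}
There is an open and dense set $\cM\subset\cE$ of exponentially mixing maps that satisfy
\eqref{eq.transversal}. For $f\in\cM$ and every non-empty open set $O$, the probability that
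$z_0,\dots,z_n$ all avoid $O$ decays faster than any power of $n$.
\end{proposition}

\begin{proof}
\emph{Quasi-compactness.} This step is the argument of Tsujii~\cite{Tsu23} and
DeWitt, Dolgopyat~\cite{DD}. Let $f$ satisfy \eqref{eq.transversal}.
Since $\|Df^N\|^2\ge J_N$, we have $\EE_x\log\|\xi_N\|>N\iota/4$. So there are $s\in(0,1/2)$
and $a<1$ with $\EE_x\|\xi_N\|^{-2s}<a^2$ for unit $\xi$. The operator
$\cL^N(1-\Delta)^{-s}(\cL^*)^N$ is pseudodifferential, and its principal symbol is
$\EE_x\|\xi_N\|^{-2s}$. G\aa rding's inequality gives
$$
\|\psi\circ f^N\|_{H^{-s}}\le a\|\psi\|_{H^{-s}}+C\|\psi\|_{H^{-s-1/2}} .
$$
Splitting $\psi$ into high and low frequencies and passing to the dual, we get
$$
\|\cL^N\psi\|_{H^s}\le a'\|\psi\|_{H^s}+C\|\psi\|_{L^2}\quad\text{with }a'<1,
$$
uniformly on a neighborhood of $f$. Also, $\cL$ is a contraction of $L^2$, and it depends
continuously on the map as an operator from $H^s$ to $L^2$.

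Thus $\cL$ is quasi-compact on $H^s$. Its eigenfunctions with eigenvalues of modulus $1$ span the
step functions on a partition into $k(f)$ sets, which $f$ permutes. By the stability theorem of
Keller and Liverani~\cite{KL}, the function $k$ is upper semicontinuous, and the rest of the
spectrum decays uniformly wherever $k$ is locally constant. This last condition holds on an open
and dense set, which we call $\cM$.

Fix $f\in\cM$ and $q=k(f)!$. For $g$ near $f$, let $\Pi_g$ be the conditional expectation on the
$g^q$-invariant sets. Then $\|\cL_g^{qn}\psi-\Pi_g\psi\|_{L^2}\le Ce^{-cn}\|\psi\|_{H^s}$,
uniformly in $g$. If $\psi$ is smooth, interpolation gives exponential decay in every $L^p$ with
$p<\infty$. Hence $\psi-\Pi_g\psi$ is a reverse martingale difference plus a coboundary, both in
$L^p$ (Gordin's decomposition). Burkholder's inequality then gives, for all $\eps>0$ and $p$,
\begin{equation}\label{eq.deviation}
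m\Big\{\Big|\frac1n\sum_{j<n}\psi\circ g^{qj}-\Pi_g\psi\Big|>\eps\Big\}\le C_{\eps,p}\,n^{-p},
\quad\text{uniformly in $g$.}
\end{equation}
Both claims of the proposition follow once we show that $k(f)=1$.

\emph{Connecting the components.} Suppose that $f^q$ has an ergodic component $A$ with
$0<m(A)<1$. Take a smooth $\psi$ with $\Pi_f\psi>2/3$ on $A$ and $\Pi_f\psi<1/3$ elsewhere.
For large $n$, let $R=n^{-C_0}$, and let $\ell$ be a multiple of $q$ close to $C_0\log n$.
Let $G$ be the set of points $y$ such that $d(f^j(y),y)>4R$ for $1\le j\le qn$, and
$$
\PP_y\big(d(z_j,y)>4R\text{ for }1\le j\le qn\big)\ge1/2 .
$$
If $C_0$ is large, Lemma~\ref{l.return} gives $\PP_x(z_\ell\in G)\ge0.9$ for every $x$.

Put $\delta=R^{r+1}L^{-3\ell}$. Since $m(A\setminus(A+jh))\le j\,m(A\setminus(A+h))$, the pairs
$(x,x')\in A\times A^c$ with $d(x,x')\le\delta$ have measure at least $c\delta^3$.
Pull both points of a pair back by the same branch of $f^{-\ell}$. The probabilities of that
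branch at $x$ and at $x'$ have ratio close to $1$. So both preimages lie in $G$ for at least half
of the branches, counted with their probabilities. By Fubini's theorem, there are a point $y_0$
and a vector $h$ with $|h|\le R^{r+1}$ such that
$$
Y=\{y\in B(y_0,R)\cap A\cap G:\ y+h\in G\setminus A\}\quad\text{satisfies}\quad m(Y)\ge n^{-C}.
$$
Let $g=f\circ\varphi$, where $\varphi$ is given by (P) and is the translation by $h$ on $B(y_0,R)$.

With probability at least $m(Y)/2$, a $g$-orbit of length $2qn$ consists of an $f$-orbit in $A$
that ends at some $y\in Y$, followed by the $f$-orbit of $y+h\notin A$. By \eqref{eq.deviation}
for $f$, the averages of $\psi$ over the two halves differ by more than $1/4$ for most of these
orbits. Since $\Pi_g\psi$ is $g^q$-invariant, this contradicts \eqref{eq.deviation} for $g$.
\end{proof}

\section{A uniform gap}\label{s.gap}

\begin{proposition}\label{p.gap}
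If $f\in\cM$ and $\lambda_-(f)\le0$, then $f\in\cG$.
\end{proposition}

\begin{proof}
Suppose that \eqref{eq.gap} fails for every $N$. Taking Ces\`aro limits and then an ergodic
component, we find an ergodic stationary measure for the chain $(z_n,\xi_n/\|\xi_n\|)$ that gives
$\EE_x\log(\|\xi_1\|^2/J_1)$ a non-positive integral. Its projection $\mu$ to $\TT$ is an ergodic
$f$-invariant measure whose pasts have the laws $\PP_x$. Integrating \eqref{eq.transversal} gives
$\lambda_+(\mu)-\lambda_-(\mu)\le\iota/2$. As $\lambda_+(\mu)+\lambda_-(\mu)\ge\iota$, both
exponents of $\mu$ are positive.

By Pesin's unstable manifold theorem \cite{QXZ}, there are a point $x$, a ball around it, and a
set of $\mu$-generic pasts of positive $\PP_x$-measure whose inverse branches contract that ball
at a uniform exponential rate. By bounded distortion, these branches have positive probability
at every point of the ball, and the corresponding pasts are $\mu$-generic too.
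Since $m$ is ergodic, $\mu=m$. This contradicts $\lambda_-(f)\le0$.
\end{proof}

We write $\angle$ for the angle between lines. The following contraction estimate is modeled on
that of Le Page~\cite{LeP} for random matrices.

\begin{lemma}\label{l.contraction}
Locally $C^1$-uniformly on $\cG$, there is $\alpha>0$ such that the following hold.
\begin{enumerate}
\item[(a)] $\EE_x\angle(\xi_n,\xi'_n)^\alpha\le Ce^{-cn}\angle(\xi,\xi')^\alpha$.
\item[(b)] The limit $\Psi(x,\xi,\xi')=\lim_n\EE_x\log(\|\xi_n\|/\|\xi'_n\|)$ exists, and is
attained exponentially fast. For unit covectors,
$\EE_x\sup_n\big|\log(\|\xi_n\|/\|\xi'_n\|)\big|\le C\angle(\xi,\xi')^\alpha$.
\item[(c)] There is a measurable unit covector field $\zeta=\zeta_f$, invariant up to scalars,
such that $\int\angle\big((Df^n)^*(\chi\circ f^n),\zeta\big)\,dm\le Ce^{-cn}$ for every measurable
unit covector field $\chi$.
\item[(d)] The functions $\Lambda_n=\|(Df^n)^*(\zeta\circ f^n)\|$ satisfy
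$\int\log\Lambda_1\,dm=\lambda_+$ and $m\{\Lambda_n\le3\}\le Ce^{-cn}$.
\end{enumerate}
In particular, $\lambda_\pm$ are $C^1$-continuous on $\cG$.
\end{lemma}

\begin{proof}
For small $\alpha$, \eqref{eq.gap} and the Markov property give
$\EE_x(J_n/\|\xi_n\|^2)^\alpha\le Ce^{-cn}$ for unit $\xi$. For unit $\xi$ and $\xi'$,
$$
\sin\angle(\xi_n,\xi'_n)=\frac{J_n}{\|\xi_n\|\,\|\xi'_n\|}\,\sin\angle(\xi,\xi'),
$$
and (a) follows from the Cauchy--Schwarz inequality. The $n$-th increment of
$\log(\|\xi_n\|/\|\xi_n'\|)$ is $O(\angle(\xi_n,\xi'_n))$, which gives (b).
Integrating (a) in $x$ shows that the pull-backs of any two covector fields approach one another
exponentially fast in $L^1$. Applied to a field and its first pull-back, this gives (c).

The first estimate of the proof bounds $m\{\Lambda_n\le3\}$. It also shows that the growth rate of
$\Lambda_n$ exceeds the mean of the two exponents almost everywhere, and so it is the largest one.
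Finally, by (c), $\int\log\Lambda_1\,dm$ is a locally uniform limit of $C^1$-continuous functions
of $f$.
\end{proof}

The kernel of $\zeta_f$ is the weak Oseledets direction of $f$.

\section{Sources and a marked path}\label{s.source}

From now until Section~\ref{s.end} we assume, aiming at a contradiction, that
\begin{equation}\label{eq.standing}
\text{$\lambda_-$ vanishes identically on a non-empty open set $\cV\subset\cG\cap\cM$.}
\end{equation}
We shrink $\cV$ so that the constants in Lemmas~\ref{l.return} and~\ref{l.contraction} are uniform.

\begin{lemma}\label{l.source}
Some map in $\cV$ has a periodic point whose multipliers satisfy $|\mu_+|>|\mu_-|>1$.
\end{lemma}

\begin{proof}
Suppose not, and fix $f\in\cV$. Let $K$ be a large constant and let $\ell\to\infty$. Tile $\TT$
by squares $B_i$ of side $\rho=\ell^{-K}$, and put $\cB=\bigcup_iB_i\cap f^{-\ell}(B_i)$.
Since $s<1/2$, we have $\|G\one_{B_i}\|_{H^s}\le C\|G\|_{\rm Lip}$. Applying \eqref{eq.mixing} to
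$G\one_{B_i}$ and to $\one_{B_i}$ gives, for $0\le j\le\ell$,
\begin{equation}\label{eq.bridge}
\begin{aligned}
\int_\cB G\,dm&=\rho^2\int G\,dm+O(\rho^{-2}e^{-c\ell}\|G\|_{\rm Lip}),\\
\int_\cB G\circ f^j\,dm&=\rho^2\int G\,dm+O(\rho^{-2}e^{-cj}\|G\|_{\infty}).
\end{aligned}
\end{equation}
Let $\PP'$, $\EE'$ refer to $m$ conditioned on $\cB$. Define
$$
\Sigma(y)=\log\frac{|\det Df^\ell(y)|}{\Lambda_\ell(y)}
\quad\text{and}\quad
R(y)=\frac13\min\Big\{\frac1\ell,\ \min_{0<j<\ell}d(f^j(y),y)\Big\}.
$$
We claim that, with exponents $c$ independent of $K$,
\begin{enumerate}
\item[(i)] $\EE'\Sigma=O(e^{-c\ell})$ and $\PP'(\Lambda_\ell\le3)\le Ce^{-c\ell}$;
\item[(ii)] $\PP'(R(y)\le R)\le C\ell R^c$ for $\rho\le R<1/(3\ell)$;
\item[(iii)] $\EE'\angle(\zeta(y),\zeta(f^\ell(y)))\le C\rho^c$.
\end{enumerate}
By Lemma~\ref{l.contraction}(c), $\zeta$ is $Ce^{-ck}$-close in $L^1$ to an $e^{Ck}$-Lipschitz
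field $\zeta^{(k)}$, for every $k$. Fix a small $b>0$. The function $\Sigma$ is a Birkhoff sum of
$\log(J/\Lambda_1)$, whose integral is $\lambda_-=0$. For the terms with $j>b\ell$ use the second
line of \eqref{eq.bridge}. For the others use the first line, after replacing $\zeta$ by
$\zeta^{(k)}$ with $k\approx b\ell$. Together with Lemma~\ref{l.contraction}(d), this gives (i).

For (ii), treat each $j$ separately and use the last claim of Lemma~\ref{l.return}. If $j\le b\ell$,
apply the first line to a Lipschitz majorant of the indicator of $\{d(f^j(y),y)\le3R\}$.
If $j>b\ell$, that event implies $d(f^{\ell-j}(x),x)\le5R$ for $x=f^j(y)$, and the second line
applies. For (iii), compare $\zeta$ with $\zeta^{(k)}$ at $y$ and at $f^\ell(y)$, where
$k\approx c\log(1/\rho)$, and use \eqref{eq.bridge} in the same way.

Call $y\in\cB$ \emph{closable} if $\Lambda_\ell(y)>3$, and both $\rho$ and the angle in (iii) are
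at most $R(y)^{r+1}$. By (i)--(iii), this fails with probability at most $C\ell\rho^c$.
Let $y$ be closable, $z=f^\ell(y)$ and $0\le t\le R(y)^{r+1}$. By (P), there is $\varphi$
supported in $B(y,2R(y))$, with $f\circ\varphi\in\cV$, such that $\varphi(z)=y$ and
$D\varphi(z)^*\zeta(y)=\pm e^{-t}\zeta(z)$. Then $z$ is periodic for $f\circ\varphi$, and its
multipliers have moduli $\Lambda_\ell(y)e^{-t}>1$ and $e^{\Sigma(y)+t}$. Our supposition forces
$\Sigma(y)\le-R(y)^{r+1}$.

By (ii), $R(y)\ge\ell^{-C_0}$ with probability at least $1/2$, where $C_0$ does not depend on $K$.
Since $|\Sigma|\le C\ell$, we get $\EE'\Sigma\le-\ell^{-C_0(r+1)}/4+C\ell^2\rho^c$.
For large $K$ this contradicts (i).
\end{proof}

Let $p$ be such a point, let $h$ be the local inverse of the return map at $p$, and let $F^+$ and
$F^-$ be the eigendirections. Take a preimage $q$ of $p$ outside the periodic orbit, and a small
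neighborhood $O$ of $p$ that $h$ contracts into itself.

The forward orbit of $q$ is finite and does not return to $q$. So a backward orbit that starts in
$B(q,R)$ needs at least $c\log(1/R)$ steps to return to $B(q,2R)$. By Lemma~\ref{l.return}, it
returns within $R^{-c}$ steps with probability $o(1)$ as $R\to0$. By Proposition~\ref{p.mixing},
some $q'\in B(q,R^{r+1})$ therefore has a backward orbit that reaches $O$ without returning.
Use (P) to compose the map with a translation that sends $q'$ to $q$. Now $p$ has a backward
orbit through $q'$ that converges to the periodic orbit. Let $h'$ be the inverse branch along it,
from $p$ to a point of $O$. A further small rotation at $q'$ ensures that
$D(h^kh')(p)F^-\to F^-$ as $k\to\infty$, because only one direction at $h'(p)$ fails to converge
to $F^-$. Denote the resulting map in $\cV$ by $f$.

Choose a small disk $B$ around $p$ and a cone $\cC$ around $F^-$, not containing $F^+$, that $h$
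maps strictly into themselves. For large $k$, the blocks $A_0=h^k$ and $A_1=h^kh'h^k$ are
contractions of $B$ into a compact subset, and they map $\cC$ strictly into itself. Apply them in
the order
$$
A_1,\ A_0,\ A_1,\ A_0,\ A_0,\ A_1,\ A_0,\ A_0,\ A_0,\ A_1,\ \dots
$$
This defines inverse branches $H_k:B\to\TT$ of $f^k$ for all $k\ge0$. We call
$p_k=H_k(p)$ the \emph{marked path}, we call the inverse branch of $f$ that follows it the
\emph{main branch}, and we refer to $k$ as \emph{depth}. The letter $T$ will denote a large depth
at which a block ends. The path has three properties.
\begin{enumerate}
\item[(H1)] Any $n$ consecutive main branches contract by $Ce^{-cn}$. So there is $\gamma>0$ such
that $\|Df^n\|\le C|\det Df^n|^{1-\gamma}$ along the path.
\item[(H2)] Some open disk $P_0\subset B$ is at positive distance from $\bigcup_{k\ge1}H_k(B)$.
\item[(H3)] $d(p_k,p_{k'})\ge\exp(-T^{2/3})$ whenever $T^{3/4}\le k<k'\le T$.
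\end{enumerate}
For (H2), note that this union meets $B$ only in $h(B)$ and in finitely many arbitrarily small
sets. For (H3), the path comes close to $q'$ once in each block $A_1$, and the intervals between
these visits have distinct lengths, of size $O(\sqrt T)$. If $p_k$ and $p_{k'}$ were closer than
stated, their forward orbits would make two consecutive visits at the same times, and this forces
$k=k'$.

The slope of the line field $DH_T^{-1}F^+$ is obtained by iterating uniform contractions over
contracting maps. So its derivatives of every order are bounded uniformly in $T$, and it converges
exponentially fast to a smooth line field on $B$. The same is true of the normalized density
$\varrho/\varrho_0$, where
$$
\varrho(x)=|\det DH_T(x)|\quad\text{and}\quad\varrho_0=\varrho(p).
$$
Fix coordinates $(u,v)$ around a point of $P_0$ such that $\partial_u$ spans the limit line field
and $du\,dv$ is the limit density. Fix an open coordinate rectangle $P$, centered at the origin,
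with closure in $P_0$. For $g\in\cV$ define the slope $\sP_g:P\to\mathbb R\cup\{\infty\}$ by
$$
\zeta_g\ \text{ is proportional to }\ du-\sP_g\,dv .
$$

\begin{proposition}\label{p.rigidity}
Let $g\in\cV$ coincide with $f$ outside $P_0$. Then, for almost every $v$, the function
$u\mapsto\sP_g(u,v)$ agrees with an affine function almost everywhere on the set where it is
finite.
\end{proposition}

By (H2), such a map $g$ has the same marked path and the same coordinates as $f$. So we may
assume that $g=f$ in the proof, which occupies the next two sections.

\section{Integration by parts}\label{s.parts}

We fix constants in the following order, each one small or large in terms of the previous ones:
\begin{equation}\label{eq.order}
\kappa,\ \ K_1,\ \ K_2,\ \ \tau,\ \ \theta,\ \ \eta,\ \ M,\ \ \nu,\ \ \eps .
\end{equation}
The Greek letters are small, except for $\nu$. The numbers $K_1$, $K_2$, $M$ and $\nu$ are large
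integers. Then $T\to\infty$. Constants $C$ and $c$ \emph{in exponents} do not depend on $\tau$ or
on any later constant. Put
$$
t_0=e^{-K_1T},\quad n=K_2T,\quad N=n+4T,\quad R=e^{-\eta T},\quad\Delta=T/\nu .
$$
Also put $K_3=4(K_2+5)$ and $r_1=2K_3+r+10$. The choice of $\nu$ makes $M^2\Delta$ much smaller
than $\eta T$.

\subsection{Random parameters}

Take depths $k_1=\lceil\theta T\rceil<\dots<k_\nu=T-1$, equally spaced up to rounding. We refer to
$j=1,\dots,\nu$ as \emph{levels} and to $W_j=B(p_{k_j},R)$ as \emph{windows}. For $k_1\le k<T$,
let $X_k$ be the image at depth $k$, under the main branch, of the last window of depth at most $k$.
Let $X=\bigcup_kX_k$.

By (H1) and (H3), the sets $X_k$ are pairwise disjoint, the main branch maps $W_{j-1}$ into the
concentric ball $\frac14W_j$, and $H_{k_1}(B)\subset\frac14W_1$. The sets $H_k(P_0)$ with $k<k_1$
or $k=T$ do not meet $X$. For $k\ge c\eta T$ this follows from (H1) and (H3). For smaller $k$ it
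follows from (H2), because $f^k(X)$ is close to the path.

At each depth, let $\omega_k$ be the pull-back of the area form by the main branch from depth $k$
to depth $T$. Hamiltonians at depth $k$ are taken with respect to $\omega_k$, and they are
\emph{transported} from one depth to another by composition. On $W_j$ we use the normalized
coordinate $y=(x-p_{k_j})/R$, and we divide the form and the Hamiltonians by the constant that
makes the form standard at $y=0$.

Fix radial cut-off functions $\beta_0,\dots,\beta_M$ that equal $1$ for $|y|\le1/2$ and vanish for
$|y|\ge3/4$. We require each of them to be locally constant outside a compact subset of an open
annulus, and these $M+1$ annuli to be disjoint. Let $\pi$ range over a basis, containing $|y|^2$,
of the polynomials of degree at most $2M$ with no constant term. Let $\psi_j$ be the time-one map
of the Hamiltonian
$$
\sigma_j\sum_{l,\pi}w_{j,l,\pi}\,\beta_l\,\pi,
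\qquad\text{where }\sigma_j=e^{-\kappa k_j}\text{ and }|w_{j,l,\pi}|\le1 .
$$
The parameter $w=(w_1,\dots,w_\nu)$ ranges over a cube whose dimension does not depend on $T$.

On $W_j$ we precompose the main branch with $\psi_j$. At the last level this preserves $m$, by
the definition of $\omega_{T-1}$. At a level $j<\nu$ it changes the Jacobian of the main branch
by a compactly supported function with integral zero. We cancel that change by precomposing one
other inverse branch with a compactly supported diffeomorphism of $W_j$. Moser's argument~\cite{Mos}
provides one that depends smoothly on $w_j$ and is $O(\sigma_j)$-close to the identity in every
$C^k$ norm, in the normalized coordinate. This defines $g_w\in\cE$. Since $\eta\ll\kappa\theta/r_1$,
it tends to $f$ in $C^{r_1}$ as $T\to\infty$.

Let $H_w$ be the main branch of $g_w^{-T}$ on $B$, and let $P_w=H_w(P)$. Each $\psi_j$ preserves
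$\omega_{k_j}$, and so $|\det DH_w|=\varrho$ for every $w$. As in Section~\ref{s.source}, the line
field $DH_w^{-1}F^+$ has bounded derivatives in $(x,w)$ up to order $r_1-1$. It is
$e^{-c\theta T}$-close to $\partial_u$, because the first $k_1$ steps are unperturbed.
Hence there are coordinates $(u_w,v_w)$ near $P$, with bounded derivatives in $(x,w)$ up to order
$r_1-2$ and $e^{-c\theta T}$-close to $(u,v)$ in $C^1$, such that
\begin{equation}\label{eq.coordinates}
\partial_{u_w}\text{ spans }DH_w^{-1}F^+\quad\text{and}\quad du_w\,dv_w=(\varrho/\varrho_0)\,dm .
\end{equation}

Finally, let $S_w$ be smooth functions supported in a fixed compact subset of $P$, and let
$\Omega\ge1$ be a function on $P$. They will be chosen in Section~\ref{s.rigidity}. For now we
assume only that
\begin{equation}\label{eq.S}
\begin{aligned}
&\text{the derivatives of $S_w(x)$ in $(x,w)$ up to order $r_1-4$ are at most $e^{C\tau T}$,}\\
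&\text{the $2$-jets of $S_w$ and of $\partial_wS_w$ at $x$ are at most $\Omega(x)\le e^{C\tau T}$.}
\end{aligned}
\end{equation}
Let $\varphi_{w,t}$ be the Hamiltonian flow of $S_w$ with respect to $du_w\wedge dv_w$. Put
$$
g_{w,t}=g_w\circ\Phi,\qquad\text{where }\Phi=H_w\circ\varphi_{w,t}^{-1}\circ H_w^{-1}
\text{ on }P_w,
$$
and $\Phi$ is the identity elsewhere. Then $\Phi$ preserves $m$, and the main branch of
$g_{w,t}^{-T}$ is $H_w\circ\varphi_{w,t}$. Since $C\tau\le1$, we have $g_{w,t}\in\cV$ for
$|t|\le t_0$ if $K_1$ is large in terms of $f$ and $r$. From now on the chain is that of
$g=g_{w,t}$.

\subsection{Passes}

A \emph{pass} is a maximal interval of times during which $z_i\in X$. By (H3), during a pass the
chain follows the main branch, and a pass can only start in a window. It \emph{crosses} level $j$
if it visits $W_j$ and takes the main branch there. Its \emph{map} is the composition of its
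inverse branches, including the one by which it leaves $X$. At points outside $X$ the inverse
branches are those of $f$.

During the $c\eta T$ steps that precede a pass, the orbit stays $R^{1/2}$-close to the marked path.
By (H3) and maximality, it is outside $X$ at those times. So, for $M$ large, at most $M$ passes
meet the interval $[-N,N]$. We consider only those passes. At most $K_3$ of them cross all the
levels.

Let $\cA$ be the event $z_T\in P_w$. On $\cA$, the point $z_0\in P$ is distributed according to
$\varrho\,dm$, and there is a \emph{distinguished} pass that crosses all the levels between times
$0$ and $T$. Let $n_j$ be the number of passes that visit $W_j$. Define
$$
I_j=|\det Df^{k_j-k_{j-1}}(p_{k_j})|\quad\text{and}\quad Q=\prod_{j=2}^\nu I_j^{\,n_j-1}.
$$

\begin{lemma}\label{l.moment}
We have $\EE[Q\one_\cA]\le\varrho_0e^{C\theta T}$. Moreover, let $U\subset P$ be a set whose first
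$k\le n$ images under $f$ avoid $X$, and on which $f^k$ is injective with Jacobian at least $I$. Then
$$
\EE[Q\one_\cA\one_U(z_0)]\le\varrho_0e^{C\theta T}/I .
$$
\end{lemma}

\begin{proof}
There are polynomially many possibilities for the times at which the passes visit the windows.
Each possibility forces the chain to take the main branch between consecutive windows of each pass.
So its probability is at most $e^{CM\Delta}\prod_jI_j^{-n_j}$, and
$\prod_jI_j^{-1}\le\varrho_0e^{C\theta T}$. The condition $z_0\in U$ forces $k$ further steps,
disjoint from the previous ones, and their probability is at most $1/I$.
\end{proof}

The \emph{data} of an orbit consist of the times, levels and branches of its passes, the first
point and the $1$-jet of the map of each pass, and the points $z_i\notin X$ with $|i|\le N$.
The positions inside a pass are not part of the data. An \emph{observable} is a bounded measurable
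function of the data, with no other dependence on $(w,t)$. For instance, $Q$ and $\one_\cA$ are
observables, because $\cA$ says that a pass starts in $H_{k_1}(P)$ at time $k_1$ and crosses all
the levels.

Fix a smooth probability density $\Theta(w)$ supported in the interior of the cube. Fix also a
smooth probability density $\vartheta(t)$ supported in $(-t_0,t_0)$, with
$\int|\vartheta'|\le C/t_0$. Let $Q_0=e^T/t_0$.

\begin{proposition}\label{p.parts}
If an observable $G$ vanishes outside $\cA\cap\{Q\le Q_0\}$, then
$$
\Big|\iint\Theta(w)\vartheta'(t)\,\EE[G]\,dw\,dt\Big|
\le e^{C\theta T}\iint\vartheta(t)\,\EE\big[\,|G|\,\Omega(z_0)\,Q^{1-\gamma/2}\big]\,dw\,dt .
$$
\end{proposition}

The point is that the exponent of $Q$ is less than $1$. To prove this, we show that a change of
$t$ can be compensated by a change of $w$ that leaves the data fixed.

\subsection{Compensation}

Fix the times, levels and branches of the passes of an orbit in $\cA\cap\{Q\le Q_0\}$. Regard the
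first points $y=(y_i)$ of the passes as independent variables. Let $\cJ_i(w,t,y_i)$ be the $1$-jet
at $y_i$ of the map of the $i$-th pass.

\begin{lemma}\label{l.compensation}
There is a smooth function $Z(w,t,y)$, defined for all parameters and all $y$ near the given value,
such that
\begin{equation}\label{eq.compensation}
\partial_t\cJ_i+\partial_w\cJ_i\cdot Z=0\quad\text{for every $i$.}
\end{equation}
At the given value of $y$,
$$
|Z|+|\partial_wZ|\le e^{C\theta T}\,\Omega(z_0)\,Q^{1-\gamma/2}.
$$
The formula for $Z$ involves only finitely many choices, which are determined by the data.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to Hamiltonians.} Call a level $j<\nu$ \emph{blocked} if some pass visits
$W_j$ without crossing it. We also declare level $1$ to be blocked. We use only variations
$\dot w$ with $\dot w_j=0$ at blocked levels, so that the corrections on the other branches play
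no role. The \emph{class} of a pass is the last unblocked level that it crosses. Passes with no
class are not affected by the variations, and we ignore them.

For a pass that crosses all the levels, the map is the main branch of $g_w$ preceded by
$\varphi_{w,t}$, transported to level $1$. Its \emph{nodes} are the points of the windows on the
$g_w$-orbit of the displaced first point. The nodes of any other pass are its actual positions
in the windows.

Let $Y_j=\int_0^1\dot S_j\circ\psi_j^s\,ds$, where $\psi_j^s$ is the flow that defines $\psi_j$ and
$\dot S_j$ is the variation of its Hamiltonian. The variation of $\psi_j$ is $D\psi_j$ applied to
the Hamiltonian field of $Y_j$. Likewise, the variation of $\varphi_{w,t}$ in the direction
$(1,\dot w)$ is the Hamiltonian field, at the displaced point, of
$$
S_w+S'\dot w,\qquad\text{where }S'=\int_0^t\partial_wS_w\circ\varphi_{w,-s}\,ds .
$$
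All main branches preserve the forms $\omega_k$. So \eqref{eq.compensation} holds for a pass if
the sum of the Hamiltonians that it meets, transported to a common level, has vanishing first and
second derivatives at its node. We first solve this problem with an arbitrary function $S$,
supported in $P$, in place of $S_w+S'\dot w$.

\emph{Step 2: an induction on the levels.} At each level choose the first cut-off $\beta_l$ whose
annulus contains no node. This depends only on $y$, since all nodes other than first points lie in
$\frac14W_j$. The nodes surrounded by that annulus are \emph{active}. The others are first points
of passes, and $\beta_l$ vanishes near them.

We construct functions $\rho_{a,j}$, for $a\ge j$, supported in $\frac14W_j$, with the following
property. For each pass of class $a$ that visits $W_j$, the function $\rho_{a,j}$ has the same
first and second derivatives at the node as the sum of the Hamiltonians that the pass has met
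before level $j$. To begin with, $\rho_{\nu,1}$ is the transport of $S$, and $\rho_{a,1}=0$ for
$a<\nu$.

At level $j$ we select a function $\rho_*$ to be cancelled:
\begin{itemize}
\item if $j$ is blocked, $\rho_*=0$;
\item if some pass has class $j$, then $\rho_*=\rho_{j,j}$;
\item otherwise we call $j$ \emph{free}, and $\rho_*=\rho_{a,j}$ for a class $a$ with the largest
number of active nodes.
\end{itemize}
Let $\cK$ be the interpolation operator of Lemma~\ref{l.kergin} for all the active nodes. Choose
$\dot w_j$, using only the coefficients of $\beta_l$ times polynomials in the range of $\cK$, so that
$\cK Y_j=-\cK\rho_*$. This is possible because $\cK Y_j/\sigma_j$ is an $O(\sigma_j)$-perturbation
of the identity as a function of those coefficients. The function $Y_j$ vanishes near the inactive
nodes. If $j$ is the class of some passes, their total Hamiltonian now has the required property.

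For $a>j$, let $\pi_{a,j}$ be the polynomial that interpolates $\rho_{a,j}-\rho_*$ at the active
nodes \emph{of class $a$ only}. It is zero if there are no such nodes. Let $\rho_{a,j+1}$ be the
transport of $\beta_l\pi_{a,j}$ to level $j+1$. A pass that starts at level $j+1$ does so outside
the image of $W_j$, where these functions vanish. So the required property persists.
The outcome is a linear operator $\cZ:S\mapsto\dot w$, which depends smoothly on $(w,t,y)$.

\emph{Step 3: the bounds.} In normalized coordinates, the nonlinearity of $f^{k_j-k_{j-1}}$ is
$O(Re^{CM\Delta})=o(1)$ up to order $2M+1$. The normalization of Hamiltonians gains a factor
$I_j^{-1}$. So, by (H1), transport from level $j-1$ to level $j$ has norm at most
$CI_j^{(1-\gamma)k-1}$ on $C^k$, for $k\le2M+1$.

Let $j$ be free, and let $m_j$ be the largest number of active nodes in a class other than the
selected one. If $m_j=0$, all the polynomials $\pi_{a,j}$ vanish. In any case
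\begin{equation}\label{eq.half}
2m_j\le n_j ,
\end{equation}
because the selected class is at least as large. Interpolation at $m_j$ nodes uses $2m_j$
derivatives. So the size of the polynomials is multiplied at level $j$ by at most
$$
CI_j^{2m_j(1-\gamma)-1}\le CI_j^{(1-\gamma)(n_j-1)} .
$$
At most $2M+2$ levels are not free, and at each of them, apart from the first, the factor is at
most $e^{CM\Delta}$.

Differentiating one step with respect to $w$ gives two terms. One is the same step applied to
$\partial_w\pi_{a,j-1}$. The other comes from the motion of the nodes and of $\psi_{j-1}$, and is
at most $e^{CM\Delta}\max_a\|\pi_{a,j-1}\|$. So the same factors, up to constants, bound the growth of
$$
N_j=\max_a\big(\|\pi_{a,j}\|+e^{-C_1M\Delta}\|\partial_w\pi_{a,j}\|\big),
$$
for a suitable constant $C_1$. Therefore $N_j\le e^{C\theta T}Q^{1-\gamma}N_1$ for every $j$.

Next, $|\dot w_j|+|\partial_w\dot w_j|\le e^{CM\Delta}N_{j-1}/\sigma_j$. If $N_{j-1}\ne0$, then
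$n_{j'}\ge2$ at every free level $j'<j$, and so $Q\ge\exp(\iota k_j-C\theta T)$. Taking
$\kappa\le\iota\gamma/4$, we get $1/\sigma_j\le e^{C\theta T}Q^{\gamma/4}$ in that case. Thus
\begin{equation}\label{eq.Zbound}
|\cZ S|+|\partial_w(\cZ S)|\le e^{C\theta T}Q^{1-3\gamma/4}N_1 .
\end{equation}
At level $1$ only the class $\nu$ contributes, with at most $K_3$ nodes. Hence $N_1$ is at most
$e^{C\theta T}$ times the $C^{2K_3+1}$ norms of $S$ and $\partial_wS$.

Now take $S=S_w$. If class $\nu$ has two or more nodes at level $1$, then $Q\ge e^{\iota T/2}$, and
\eqref{eq.S} gives $N_1\le e^{C\tau T}\le Q^{\gamma/4}$. Otherwise its only node is that of the
distinguished pass, and $\pi_{\nu,1}$ is a Taylor polynomial of degree $2$. That node, and its
derivative in $w$, differ from their values at $t=0$ by at most $t_0e^T$. So
$N_1\le e^{C\theta T}\Omega(z_0)$. In both cases $\cZ S_w$ satisfies the bound in the statement.

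Finally, \eqref{eq.Zbound} shows that the matrix $\cZ S'$ and its derivative in $w$ have norm at
most $t_0e^{2T}Q_0^{1-3\gamma/4}$. This tends to zero if $K_1>4/\gamma$. Take
$Z=(1-\cZ S')^{-1}\cZ S_w$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.parts}}

Start the chain at time $-N$ if $z_{-N}\notin X$, and otherwise at the beginning of the pass that
contains $-N$. For each possible starting time, the starting point is distributed according to $m$
on a set that does not depend on $(w,t)$. Label the inverse branches on the universal cover. Then
$\EE[G]$ is a sum over starting times and words of branches, and an integral over starting points,
of $G$ times the probability of the word. That probability is a product of Jacobians of whole
passes and of steps outside $X$. So it is an observable too.

Fix the starting time, the starting point, the word, the times and levels of the passes, and the
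choices made in Lemma~\ref{l.compensation}. Let $O$ be the set of parameters $(w,t)$ that realize
them. Composing the prescribed branches defines the first points $y(w,t)$ smoothly near $O$.
Consider the vector field
$$
V=\partial_t+Z(w,t,y(w,t))\cdot\partial_w .
$$
By \eqref{eq.compensation} and induction along the orbit, $V$ preserves every $y_i$ and every
$\cJ_i$. So its flow preserves $O$ and all observables, as long as it stays in the parameter domain.

We claim that $\dv V$ equals the divergence of $Z$ in $w$ with $y$ held fixed. Indeed, $y_k$
depends on $w$ only through the earlier passes, so that
$\partial_wy_k=\sum_{i<k}A_{ki}\,\partial_w\cJ_i$ for some matrices $A_{ki}$. Differentiating
\eqref{eq.compensation} gives $\partial_w\cJ_i\cdot\partial_{y_k}Z=0$ for $i\ne k$. Hence
$$
\operatorname{tr}\big(\partial_{y_k}Z\cdot\partial_wy_k\big)
=\sum_{i<k}\operatorname{tr}\big(A_{ki}\,\partial_w\cJ_i\cdot\partial_{y_k}Z\big)=0,
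$$
which proves the claim.

Changing variables by the flow of $V$, and differentiating at time zero, gives
$\int_OG'\,\dv(\Theta\vartheta V)\,dw\,dt=0$ for every observable $G'$. Moreover,
$$
|\dv(\Theta\vartheta V)-\Theta\vartheta'|\le C\vartheta\,(|Z|+|\partial_wZ|).
$$
Take $G'$ to be $G$ times the probability of the word, use Lemma~\ref{l.compensation}, and sum
over everything that was fixed. \qed

\section{Proof of Proposition~\ref{p.rigidity}}\label{s.rigidity}

\subsection{A formula for the exponent}

Let $\xi^0$ be a unit covector that annihilates $DH_T(p)F^-$, and let $e_0\in F^+$ satisfy
$\xi^0(e_0)=1$. For almost every $x$, let $\chi(x)$ be the normalization of
$Dg_w^k(x)^*\xi^0$, where $k\ge0$ is the first time with $g_w^k(x)\in P_w$.

Let $\Psi$, $\zeta$ and $\Lambda_1$ be given by Lemma~\ref{l.contraction} for $g=g_{w,t}$, and write
$\Psi_0(z,\xi)=\Psi(z,\xi,\zeta(z))$. By the Markov property,
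$\Psi_0(x,\xi)=\EE_x[\Psi_0(z_1,\xi_1)-\log\Lambda_1(z_1)]$. Integrating with $\xi=\chi(x)$ gives
$$
\lambda_+(g)=\int\big[\Psi_0\big(z,Dg(z)^*\chi(g(z))\big)-\Psi_0(z,\chi(z))\big]\,dm(z).
$$
Let $b(z)=\log\|Dg_w(z)^*\chi(g_w(z))\|$. Outside $P_w$ the integrand is $b(z)$. For $z\in P_w$,
the next $T$ iterates are outside $P_w$, by (H2), and the integrand is
$$
\Psi\big(z,Dg^T(z)^*\chi(g^T(z)),\xi^0\big)-\sum_{k=1}^{T-1}b\big(g_w^k(\Phi(z))\big).
$$
Since $\Phi$ preserves $m$ and $P_w$, the terms involving $b$ have integrals independent of $t$.
So
\begin{equation}\label{eq.formula}
\lambda_+(g_{w,t})=\text{const}(w)+\EE\big[\one_\cA\,\Psi\big(z_T,Dg^T(z_T)^*\chi(z_0),\xi^0\big)\big].
\end{equation}
The left-hand side does not depend on $t$ either. Indeed, by \eqref{eq.standing} it equals
$\int\log|\det Dg_{w,t}|\,dm$, and $\Phi$ preserves $m$.

We truncate \eqref{eq.formula} to obtain an observable. Define $\chi_n$ like $\chi$, but stop also
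at the first time $k\ge n$ with $g_w^k(x)\notin X$. This occurs before time $n+T+1$.
Up to the stopping time, the orbits under $g_w$ and $g_{w,t}$ coincide. On $\cA$ put
$$
\xi'=Dg^T(z_T)^*\chi_n(z_0)\quad\text{and}\quad G=\log\big(\|\xi'_k\|/\|\xi^0_k\|\big),
$$
where the covectors are pulled back from time $T$ to the first time $T+k\ge T+n$ at which the
chain is outside $X$. Put $G=0$ outside $\cA$. Then $G$ is an observable and $|G|\le CT$.
By Lemma~\ref{l.contraction}(b) and (c), $\EE[G]$ differs from the expectation in
\eqref{eq.formula} by at most $e^{C_0T-c_0n}$, where $C_0$ and $c_0$ depend only on $f$.
Write
$$
\mathcal I(G)=\iint\Theta(w)\vartheta'(t)\,\EE[G]\,dw\,dt .
$$
Taking $K_2$ large, we conclude that
\begin{equation}\label{eq.vanishes}
|\mathcal I(G)|\le\varrho_0e^{-T}.
\end{equation}

\subsection{Forgetting the remote past}

On $\cA$ let $E=Dg^T(z_T)e_0$. This is the value at $z_0$ of the pull-back of the vector field
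$DH_w^{-1}e_0$ by $\varphi_{w,t}$. For a unit covector $\xi$ at $z_0$ define
$$
[\xi]=\log\max\{|\xi(E)|,\ \delta_0\|E\|\},\qquad\text{where }\delta_0=e^{-c_1T}
$$
and $c_1>0$ is a small constant that depends only on the marked path.

\begin{lemma}\label{l.past}
For $|t|\le t_0$ we have $\int\EE\big[\one_\cA\,|G-[\chi_n(z_0)]|\big]\,dw\le\varrho_0e^{-cT}$.
\end{lemma}

\begin{proof}
Suppose first that $|\chi_n(z_0)(E)|\ge\delta_0\|E\|$. The lines at $z_0$ whose images are not in
$\cC$ at the end of a block near depth $T/2$ form an interval around $E$ of length $e^{-cT}$.
If $c_1$ is small, $\ker\chi_n(z_0)$ is outside that interval. During the last $T/4$ steps the
orbit and the derivatives are $e^{-cT}$-close to those of the marked path, because
$\sigma_j=e^{-\kappa k_j}$. Contraction of the cone gives $\angle(\xi',\xi^0)\le e^{-cT}$. Hence
$$
\log\|\xi'\|=\log|\xi'(e_0)|+O(e^{-cT})=[\chi_n(z_0)]+O(e^{-cT}).
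$$
By Lemma~\ref{l.contraction}(b), the conditional expectation of $|G-\log\|\xi'\||$, given the
chain up to time $T$, is at most $e^{-cT}$.

Since all the quantities are $O(T)$, it remains to show that the opposite inequality has
probability at most $\varrho_0e^{-cT}$, on average over $w$. Fix a small $b>0$. If $n_j\ge2$ at
every level with $k_j\le bT$, then $Q\ge e^{\iota bT/2}$. By Lemma~\ref{l.moment}, the probability
of this is small enough. Otherwise there is such a level $j$ for which the forward $g_w$-orbit of
$z_0$ avoids $W_j$ up to time $n+2T+1$. Then it also avoids $P_w$ up to time $n+T+1$.
This event does not depend on $w_j$, and on it neither does $\chi_n(z_0)$.

Fix $z_0$ and all the parameters except the coefficient of $\beta_0|y|^2$ at level $j$. As this
coefficient varies, the line field $DH_w^{-1}F^+$, seen at depth $k_j$, turns monotonically with
speed comparable to $\sigma_j$. The map from depth $k_j$ to depth $0$ does not depend on that
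coefficient, and it distorts angles by at most $CL^{2bT}$. The effect of $\varphi_{w,t}$ on $E$ is
negligible. So the bad values of the coefficient have measure at most
$C\delta_0L^{2bT}e^{\kappa bT}$, which is at most $e^{-cT}$ for small $b$.
\end{proof}

\subsection{Three typical points}

Let $T'=\lfloor\tau T\rfloor$ and $\lambda=\lambda_+(f)$. Lifting $f$ to the plane, put
$$
U(x)=\{x':|f^{T'}(x')-f^{T'}(x)|\le e^{-\eps T'}\}
\quad\text{and}\quad\delta=e^{-(\lambda+2\eps)T'}.
$$
Let $\tilde\chi$ be the normalization of $(Df^{T'})^*\xi^*$, where $\xi^*$ is a constant unit covector.

\begin{lemma}\label{l.typical}
For almost every $\xi^*$, and almost every $x\in P$ at which $\sP_f(x)$ is finite, the following
hold as $T\to\infty$.
\begin{enumerate}
\item[(a)] $U(x)$ shrinks to $x$, its first $T'$ images avoid $X$, and $f^{T'}$ is injective on it,
with Jacobian $e^{(\lambda+o(1))T'}$.
\item[(b)] $\tilde\chi$ converges to $\pm\zeta_f(x)$ uniformly on $U(x)$.
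\item[(c)] There is a curve through $x$, independent of $w$, whose $C\delta$-neighborhood lies in
$U(x)$ for any fixed $C$. In the coordinates $(u_w,v_w)$ it is a graph $u=\Gamma(v)$ over
$|v-v_w(x)|\le e^{-2\eps T'}$. The slope of $\Gamma$ is bounded, and its derivatives in $(v,w)$ up
to order $r_1-3$ are at most $e^{o(T')}$.
\item[(d)] $\iint_{U(x)}\angle(\chi_n,\tilde\chi)\,dm\,dw\le e^{-(\lambda+c)T'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The exponents of $f$ are $\lambda$ and $0$. So, for almost every $x$, the inverse of the derivative
along any piece of the orbit $x,\dots,f^{T'}(x)$ has norm at most $e^{o(T')}$. By induction on the
number of steps, the inverse branches along this orbit have derivatives of any fixed order at most
$e^{o(T')}$ on the ball of radius $e^{-\eps T'}$ around $f^{T'}(x)$, and their Jacobians have
distortion $1+o(1)$. By the Borel--Cantelli lemma, the points $f^k(x)$ with $k\le T'$ are eventually
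at distance at least $T^{-3}$ from $p_1,\dots,p_T$. This gives (a), and also
$\|Df^{T'}\|\le e^{(\lambda+o(1))T'}$ on $U(x)$.

Let $H'$ be the full inverse branch, and let $e$ be a unit vector in $\ker\xi^*$. For almost every
$\xi^*$ and $x$, the covector $Df^{T'}(x)^*\xi^*$ has norm $e^{(\lambda+o(1))T'}$, and its direction
converges to $\zeta_f(x)$. Dividing by the Jacobian, $\|DH'e\|=e^{o(T')}$ at the center of the ball.
The vector $DH'e$ spans $\ker\tilde\chi$, and it varies by at most $e^{-\eps T'+o(T')}$ on the ball.
This gives (b). For (c), take a piece of the image under $H'$ of the line through $f^{T'}(x)$ in
the direction $e$. It is transverse to $\partial_u$ because $\sP_f(x)$ is finite.

Let $q(x')=\int\angle(\chi_n,\tilde\chi)(x')\,dw$ if the first $T'$ iterates of $x'$ avoid $X$, and
$q(x')=0$ otherwise. At the former points both covectors are pull-backs by $g_w^{T'}$. So
$\int q\,dm\le Ce^{-cT'}$, by Lemma~\ref{l.contraction}(c). The relation $x'\in U(x)$ is symmetric,
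and therefore
$$
\int|\det Df^{T'}(x)|\int_{U(x)}q\,dm\ dm(x)\le C\int q\,dm .
$$
Now (d) follows from the Borel--Cantelli lemma.
\end{proof}

The maps $g_w$ do not depend on $S_w$. So we are free to choose $S_w$ now. Take three points
$x_i=(u_i,v_0)$, with $u_1<u_2<u_3$, that satisfy Lemma~\ref{l.typical}. Let $\Gamma_i$ be their
curves, and let $U=\bigcup_iU(x_i)$. We will prove that
\begin{equation}\label{eq.affine}
(u_3-u_2)\sP_f(x_1)+(u_1-u_3)\sP_f(x_2)+(u_2-u_1)\sP_f(x_3)=0 .
\end{equation}
By Fubini's theorem, this implies Proposition~\ref{p.rigidity}.

Let $b(v)\ge0$ be a standard bump function of height $1$ and width $e^{-3\eps T'}$, centered at
$v_0$. Since $\eps T'\ll\theta T$, the three graphs are defined over its support for every $w$.
Let $\Upsilon$ be smooth and convex, with $\Upsilon(y)=0$ for $y\le-1$ and $\Upsilon(y)=y$ for
$y\ge1$. Put $q_1=\Gamma_3-\Gamma_2$, $q_2=\Gamma_1-\Gamma_3$ and $q_3=\Gamma_2-\Gamma_1$.
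In the coordinates $(u_w,v_w)$, which we now write simply as $(u,v)$, define
$$
S_w(u,v)=b(v)\sum_{i=1}^3q_i(v)\,\delta\,\Upsilon\Big(\frac{u-\Gamma_i(v)}\delta\Big).
$$
Since $\sum q_i=\sum q_i\Gamma_i=0$, this has compact support in $P$. It is affine in $u$ outside
the three strips $|u-\Gamma_i(v)|\le\delta$, which lie well inside $U$.

Condition \eqref{eq.S} holds with
$$
\Omega=e^{C\eps T'}(1+\delta^{-1}\one_U).
$$
For $\partial_wS_w$, note that the function $u_w-\Gamma_i(v_w)$ vanishes on a curve that does not
depend on $w$. So its derivative in $w$ is a smooth multiple of itself, and differentiating in $w$
costs no additional power of $\delta$.

\subsection{Conclusion}

Let $\chi^\sharp=\tilde\chi$ on $U$ and $\chi^\sharp=\chi_n$ elsewhere. On $\cA$ write
$G=G_0+G_1+G_2$, where
$$
G_0=[\chi^\sharp(z_0)],\qquad G_1=[\chi_n(z_0)]-[\chi^\sharp(z_0)],\qquad G_2=G-[\chi_n(z_0)],
$$
and set all three equal to zero outside $\cA$. They are observables of size $O(T)$.

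Consider $G_1$ and $G_2$. By Lemma~\ref{l.moment}, their parts on $\{Q>Q_0\}$ contribute to
$\mathcal I$ at most $CT\varrho_0e^{C\theta T}/(t_0Q_0)\le\varrho_0e^{-T/2}$. To the other parts
apply Proposition~\ref{p.parts}, and then H\"older's inequality with exponents $1/(1-\gamma/2)$ and
$2/\gamma$. For $G_2$, Lemmas~\ref{l.moment} and~\ref{l.past} give
$$
|\mathcal I(G_2)|\le\varrho_0e^{-T/2}+\varrho_0e^{C\theta T+C\tau T-cT}\le\varrho_0e^{-cT}.
$$
The function $G_1$ vanishes unless $z_0\in U$. There $\tilde\chi$ is uniformly transverse to $E$, by
Lemma~\ref{l.typical}(b), and so $|G_1|\le CT\angle(\chi_n,\tilde\chi)$. Use the second part of
Lemma~\ref{l.moment} together with Lemma~\ref{l.typical}(a) and (d). This gives
$$
\begin{aligned}
|\mathcal I(G_1)|
&\le\varrho_0e^{-T/2}+\varrho_0\,e^{C\theta T+C\eps T'}\,\delta^{-1}
\big(e^{-\lambda T'}\big)^{1-\gamma/2}\big(e^{-(\lambda+c)T'}\big)^{\gamma/2}\\
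&\le\varrho_0e^{-cT'} .
\end{aligned}
$$
Here we used that $\theta\ll\tau$. With \eqref{eq.vanishes}, it follows that
\begin{equation}\label{eq.G0}
|\mathcal I(G_0)|\le\varrho_0e^{-cT'} .
\end{equation}

Now we compute this term. By \eqref{eq.coordinates}, $\EE[G_0]=\varrho_0\int G_0\,du\,dv$ and
$DH_w^{-1}e_0=\pm e^{a}\partial_u$ for some function $a$. So
$E=\pm e^{a\circ\varphi_{w,t}}\,\varphi_{w,t}^*\partial_u$, and the integral of
$a\circ\varphi_{w,t}$ does not depend on $t$.

Outside $U$, the vector $\varphi_{w,t}^*\partial_u$ is a multiple of $\partial_u$, because $S_w$ is
affine in $u$ there. On $U$, the maximum in the definition of $G_0$ is attained by the first term.
Let $\tilde\sP$ be the slope of $\tilde\chi$ on $U$, and zero elsewhere. In both regions, up to
terms whose integrals do not depend on $t$,
$$
G_0=\log\big|(du-\tilde\sP\,dv)(\varphi_{w,t}^*\partial_u)\big| .
$$
The flow is generated by $\partial_vS_w\,\partial_u-\partial_uS_w\,\partial_v$. So the derivative
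of this expression in $t$ is
$$
-\partial_u\partial_vS_w-\tilde\sP\,\partial_u^2S_w+O(t_0e^T),
$$
and the first term has integral zero. Therefore, by Lemma~\ref{l.typical}(b),
$$
\begin{aligned}
\mathcal I(G_0)/\varrho_0
&=\int\Theta(w)\int\tilde\sP\,\partial_u^2S_w\,du\,dv\,dw+O(t_0e^T)\\
&=\big(\Xi+o(1)\big)\int b(v)\,dv ,
\end{aligned}
$$
where $\Xi$ is the left-hand side of \eqref{eq.affine}. Since $\int b\ge ce^{-3\eps T'}$ and
$\eps$ is small, \eqref{eq.G0} forces $\Xi=0$. This proves Proposition~\ref{p.rigidity}. \qed

\section{Proof of Theorems~\ref{t.A} and~\ref{t.B}}\label{s.end}

We first show that Proposition~\ref{p.rigidity} leads to a contradiction. Let $x_0\in P$ be
non-periodic, let $R\to0$, and put $\sigma=R^{r+1}$ and $k=\lceil\log^2R\rceil$. Let
$g=f\circ\varphi\in\cV$, where $\varphi$ is supported in $B(x_0,2R)$. By
Lemma~\ref{l.contraction}(c), applied to $f$ and to $g$,
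\begin{equation}\label{eq.compare}
\angle\big(\zeta_g(x),\ D\varphi(x)^*\zeta_f(\varphi(x))\big)\le e^{-ck}=o(\sigma)
\end{equation}
for all $x$ outside an \emph{exceptional} set. That set consists of a set of measure $e^{-ck}$ and
of the points $x$ such that $f^j(\varphi(x))\in B(x_0,2R)$ for some $1\le j\le k$. Its measure is
$O(kR^2)$. It occupies a proportion $o(1)$ of $B(x_0,2R)$, by Lemma~\ref{l.return} and because the
first return time to that ball tends to infinity.

Suppose that $\sP_f$ is infinite almost everywhere. Take $\varphi$ to be the rotation by $\sigma$
on $B(x_0,R)$. Then \eqref{eq.compare} shows that $\sP_g$ is finite on a set of positive measure.
So, replacing $f$ by $g$ if necessary, we may assume that $\sP_f$ is finite on a set of positive
measure.

By Proposition~\ref{p.rigidity}, there are a constant $A$ and a set $Y\subset P$ of positive
measure with the following properties. On $Y$ we have $\sP_f=a_0(v)+a_1(v)u$, with $|a_0|,|a_1|\le A$.
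Every horizontal segment $\{v=\text{const}\}$ that meets $Y$ does so in a set of length at least
$1/A$. Let $x_0=(u_0,v_0)$ be a non-periodic density point of $Y$. Let $\varphi$ be the time-one map
of the Hamiltonian $\sigma(v-v_0)^2/2$, with respect to $m$, cut off between $B(x_0,R)$ and
$B(x_0,2R)$. On $B(x_0,R/2)$ the map $\varphi$ preserves $v$, and for some constant $a\ne0$,
$$
u\circ\varphi=u+O(\sigma R),\quad
\partial_u(u\circ\varphi)=1+O(\sigma R),\quad
\partial_v(u\circ\varphi)=a\sigma+O(\sigma R).
$$

Discard a set of values of $v$ of measure $o(R)$. On each remaining horizontal segment, the
exceptional set and the ball $B(x_0,2R)$ together have length $o(1)$. If such a segment meets $Y$,
then \eqref{eq.compare} gives $\sP_g=a_0+a_1u+o(\sigma)$ on a subset of length at least $1/(2A)$.
By Proposition~\ref{p.rigidity}, applied to $g$, this holds at almost every point of the segment
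where $\sP_g$ is finite.

On the other hand, most points $x\in B(x_0,R/2)$ lie on such a segment, are not exceptional, and
satisfy $\varphi(x)\in Y$. At those points \eqref{eq.compare} gives
$$
\sP_g(x)=\frac{\sP_f(\varphi(x))-\partial_v(u\circ\varphi)}{\partial_u(u\circ\varphi)}+o(\sigma)
=a_0+a_1u-a\sigma+o(\sigma).
$$
This is a contradiction. So \eqref{eq.standing} is impossible.

Since $\cM$ is open and dense, this proves the second claim of Theorem~\ref{t.B}. The first claim
is in Lemma~\ref{l.contraction}.

For Theorem~\ref{t.A}, consider the set $\{f\in\cM:\lambda_-(f)\ne0\}$. The function $\lambda_+$ is
upper semicontinuous and $\lambda_++\lambda_-$ is continuous. So the condition $\lambda_->0$ is
open. If $f\in\cM$ and $\lambda_-(f)<0$, then $f\in\cG$ by Proposition~\ref{p.gap}, and $\lambda_-$
is continuous at $f$. Thus the set is open. If it were not dense, $\lambda_-$ would vanish on an
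open subset of $\cM$. That subset would lie in $\cG$, again by Proposition~\ref{p.gap}, and this
contradicts Theorem~\ref{t.B}. \qed

\appendix

\section{Interpolation}\label{a.kergin}

The following is a form of Kergin interpolation \cite{Ker,Mic}. Newton interpolation along orbits
was used in perturbation theory by Kaloshin and Hunt~\cite{KH}. Kergin interpolation was used to
handle colliding points of random fields by Gass, Stecconi~\cite{GS} and Ancona, Letendre~\cite{AL}.

\begin{lemma}\label{l.kergin}
Let $y_1,\dots,y_k$ be points of a disk in the plane, not necessarily distinct. There is a linear
operator $\cK$, from smooth functions on the disk to polynomials of degree at most $2k$ with no
constant term, with the following properties.
\begin{enumerate}
\item[(a)] $\cK S$ and $S$ have the same first and second derivatives at every $y_i$.
\item[(b)] $\cK$ is the identity on its range, which consists of all such polynomials, and $\cK S$
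depends only on the germ of $S$ along the convex hull of the points.
\item[(c)] $\cK S$ depends smoothly on the points. Uniformly in them,
$\|\cK S\|\le C_k\|S\|_{C^{2k}}$ and $\|\partial_y\cK S\|\le C_k\|S\|_{C^{2k+1}}$.
\end{enumerate}
For $k=1$, $\cK S$ is the Taylor polynomial of degree $2$, up to a constant.
\end{lemma}

\begin{proof}
List each point twice, as $x_1,\dots,x_{2k}$. Write $\int_{[x_1,\dots,x_j]}F$ for the integral of
$F(\sum t_ix_i)$ over the standard simplex. Define $\cK S$ by the conditions
$$
\int_{[x_1,\dots,x_j]}D^j(S-\cK S)=0\quad\text{for }j=1,\dots,2k .
$$
They form a triangular system for the homogeneous parts of $\cK S$, with constant diagonal.
This gives (b) and (c). For $F=D(S-\cK S)$, Newton's formula reads
$$
\begin{aligned}
F(x)&=\sum_{j=1}^{2k}\int_{[x_1,\dots,x_j]}D^{j-1}F\,(x-x_1,\dots,x-x_{j-1})\\
&\qquad+\int_{[x_1,\dots,x_{2k},x]}D^{2k}F\,(x-x_1,\dots,x-x_{2k}).
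\end{aligned}
$$
The sum is zero, and the last term vanishes to second order at every $y_i$. This gives (a).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} M. Ancona and T. Letendre, \emph{Multijet bundles and application to the finiteness of
moments for zeros of Gaussian fields}, arXiv:2307.10659.

\bibitem{And} M. Andersson, \emph{Stably ergodic endomorphisms with positive Lyapunov exponents},
arXiv:2610.17000.

\bibitem{ACS} M. Andersson, P. D. Carrasco and R. Saghin, \emph{Non-uniformly hyperbolic
endomorphisms}, arXiv:2206.08295.

\bibitem{BB} A. Baraviera and C. Bonatti, \emph{Removing zero Lyapunov exponents}, Ergodic Theory
Dynam. Systems 23 (2003).

\bibitem{BT} P. Berger and D. Turaev, \emph{On Herman's positive entropy conjecture}, Adv. Math.
349 (2019).

\bibitem{Boc02} J. Bochi, \emph{Genericity of zero Lyapunov exponents}, Ergodic Theory Dynam.
Systems 22 (2002).

\bibitem{DD} J. DeWitt and D. Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms},
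arXiv:2503.06855.

\bibitem{GS} L. Gass and M. Stecconi, \emph{The number of critical points of a Gaussian field:
finiteness of moments}, Probab. Theory Related Fields (2024).

\bibitem{Jan} V. Janeiro, \emph{Existence of robust non-uniformly hyperbolic endomorphism in
homotopy classes}, J. Dyn. Control Syst. (2023).

\bibitem{KH} V. Kaloshin and B. Hunt, \emph{Stretched exponential estimates on growth of the number
of periodic points for prevalent diffeomorphisms I}, Ann. of Math. 165 (2007).

\bibitem{KL} G. Keller and C. Liverani, \emph{Stability of the spectrum for transfer operators},
Ann. Scuola Norm. Sup. Pisa 28 (1999).

\bibitem{Ker} P. Kergin, \emph{A natural interpolation of $C^K$ functions}, J. Approx. Theory 29
(1980).

\bibitem{LeP} \'E. Le Page, \emph{Th\'eor\`emes limites pour les produits de matrices al\'eatoires},
Lecture Notes in Math. 928, Springer, 1982.

\bibitem{LMY} C. Liang, K. Marin and J. Yang, \emph{$C^r$-density of (non-uniform) hyperbolicity in
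partially hyperbolic symplectic diffeomorphisms}, and K. Marin, paper of the same title,
Comment. Math. Helv. 91 (2016); see also C. Liang, K. Marin and J. Yang, \emph{Lyapunov exponents of
partially hyperbolic volume-preserving maps with 2-dimensional center bundle}, Ann. Inst.
H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).

\bibitem{Mic} C. Micchelli, \emph{A constructive approach to Kergin interpolation in $\mathbb R^k$},
Rocky Mountain J. Math. 10 (1980).

\bibitem{Mos} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120
(1965).

\bibitem{OAI} OpenAI, \emph{Positive metric entropy for the standard map at large parameters},
preprint, 2026, github.com/openai/math.

\bibitem{QXZ} M. Qian, J.-S. Xie and S. Zhu, \emph{Smooth ergodic theory for endomorphisms},
Lecture Notes in Math. 1978, Springer, 2009.

\bibitem{RV} S. Ram\'\i rez and K. Vivas, \emph{Non-uniform hyperbolicity of maps on $\mathbb T^2$},
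preprint, 2023.

\bibitem{Rue} D. Ruelle, \emph{Perturbation theory for Lyapunov exponents of a toral map: extension
of a result of Shub and Wilkinson}, Israel J. Math. 134 (2003).

\bibitem{SVV} R. Saghin, P. Valenzuela-Henr\'\i quez and C. H. V\'asquez, \emph{Regularity of
Lyapunov exponents for diffeomorphisms with dominated splitting}, arXiv:2002.08459.

\bibitem{SW} M. Shub and A. Wilkinson, \emph{Pathological foliations and removable zero exponents},
Invent. Math. 139 (2000).

\bibitem{Sli} S. Slijep\v cevi\'c, \emph{Positivity of metric entropy of the standard map at large
parameters}, arXiv:2611.09361.

\bibitem{Tsu05} M. Tsujii, \emph{Physical measures for partially hyperbolic surface endomorphisms},
Acta Math. 194 (2005).

\bibitem{Tsu23} M. Tsujii, \emph{Virtually expanding dynamics}, arXiv:2203.16103.

\bibitem{VY} M. Viana and J. Yang, \emph{Continuity of Lyapunov exponents in the $C^0$ topology},
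Israel J. Math. 229 (2019).

\end{thebibliography}

\end{document}
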